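\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Null}{null}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Self-intersecting limit interfaces]{Solutions of the Allen-Cahn equation near self-intersecting minimal hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

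\begin{document}

\begin{abstract}
Let $\Gamma$ be a closed immersed minimal hypersurface with transversal double points in a closed Riemannian manifold of any dimension. We prove that $\Gamma$ is a limit interface of solutions of the Allen-Cahn equation, provided that it separates and that its Jacobi fields come from ambient isometries. The solutions have the same nullity as $\Gamma$, and their Morse index obeys a Weyl law on the set of double points. This removes the embeddedness assumption from a theorem of Caju and Gaspar. When the set of double points has positive dimension, we exclude a set of resonant values of $\e$ whose measure vanishes to infinite order at $\e=0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{n+1},g)$, $n\ge1$, be a closed Riemannian manifold. We consider the \emph{Allen-Cahn equation}
\begin{equation}\label{AC}
\e^2\Delta u-W'(u)=0\quad\text{in }M,\qquad W(u)=\tfrac12(1-u^2)^2 .
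\end{equation}
Other multiples of $W$ amount to rescaling $\e$, and other potentials are discussed in Section \ref{applications}. The solutions are the critical points of $E_\e(u)=\int_M\frac\e2|\nabla u|^2+\frac1\e W(u)$. As $\e\to0$, solutions of bounded energy concentrate on a stationary integral varifold \cite{HT}, called their \emph{limit interface}. We are concerned with the converse problem of deciding which minimal hypersurfaces arise in this way.

Pacard and Ritor\'e \cite{PR} showed that every embedded, separating, nondegenerate minimal hypersurface does; a variational proof is in \cite{DP}. Caju and Gaspar \cite[Theorem 1.1]{CG} weakened nondegeneracy to the assumption that all Jacobi fields come from isometries of $M$. They also proved that their solutions have the index and the nullity of the hypersurface. The examples of Mantoulidis \cite{Man} and Chen-Gaspar \cite{ChG} show that integrability of the Jacobi fields would not be enough.

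All of these results concern embedded hypersurfaces. For $n\ge2$ there is a reason for this: a limit interface of solutions with bounded index is embedded outside a set of dimension at most $n-7$ \cite{TW,Gua}. Solutions that converge to two crossing sheets must therefore have unbounded index. We construct such solutions in every dimension, without assuming any symmetry.

Let $\iota:\Sigma^n\to M$ be an immersion of a closed manifold, possibly disconnected or one-sided, and let $\Gamma=\iota(\Sigma)$. We say that $\Gamma$ has \emph{transversal double points} if every point has at most two preimages, and the two tangent spaces at a double point are distinct. The double points then form a closed submanifold $S^{n-1}$, possibly empty. We say that $\Gamma$ \emph{separates} if $M\setminus\Gamma$ is the disjoint union of open sets $M_\pm$ which lie on opposite sides of $\Gamma$ at every point of $\Gamma\setminus S$. Equivalently, $\Gamma$ is null-homologous mod $2$. Near $s\in S$ the set $M_+$ consists of two opposite wedges, whose opening we call $\alpha(s)\in(0,\pi)$.

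If $\iota$ is minimal, its Jacobi operator $J=\Delta_\Sigma+|A|^2+\Ric(\nu,\nu)$ acts on normal fields along $\iota$. We write $\ind(\Gamma)$ for the number of negative eigenvalues of $-J$, and $\Null(\Gamma)=\dim\ker J$.

The model for a crossing of angle $\alpha$ is a four-end solution $U_\alpha$ in the plane. Its linearized operator has exactly one negative eigenvalue $-\lambda(\alpha)$; see Proposition \ref{planar}. We regard $\lambda$ as a positive function on $S$, and we let $N(r)$ be the number of eigenvalues $\mu\le r^2$ of the problem $-\Delta_Sa=\mu\lambda a$.

\begin{theorem}\label{main}
Let $\Gamma\subset M^{n+1}$ be a closed immersed minimal hypersurface with transversal double points which separates $M$. Suppose that every Jacobi field of $\Gamma$ is the normal part of a Killing field of $M$. Then there are $\e_0,C>0$ and a set $\mathcal B\subset(0,\e_0)$ with
\[
|\mathcal B\cap(0,r)|=O(r^k)\ \text{ for every }k,\qquad \mathcal B=\emptyset\ \text{ if } n=1\text{ or }S=\emptyset,
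\]
such that for every $\e\in(0,\e_0)\setminus\mathcal B$ equation \eqref{AC} has a solution $u_\e$ with the following properties.
\begin{enumerate}
\item[(i)] $u_\e\to\pm1$ uniformly on compact subsets of $M_\pm$, and the energy measures of $u_\e$ converge to $\sigma\mathcal H^n\llcorner\Gamma$, where $\sigma=\int_{-1}^1\sqrt{2W}$.
\item[(ii)] The nullity of $u_\e$ is $n(u_\e)=\Null(\Gamma)$.
\item[(iii)] The Morse index of $u_\e$ satisfies
\[
N(\e^{-1}-C)\le m(u_\e)-\ind(\Gamma)\le N(\e^{-1}+C).
\]
\end{enumerate}
\end{theorem}

For $S=\emptyset$ this is the statement of \cite[Theorem 1.1]{CG}. For $n=1$, part (iii) reads $m(u_\e)=\ind(\Gamma)+\#S$. For $n\ge2$, Weyl's law with remainder \cite{Hor} gives
\[
m(u_\e)=\frac{|B^{n-1}_1|}{(2\pi\e)^{n-1}}\int_S\lambda^{\frac{n-1}2}+O(\e^{2-n}).
\]
As a consequence, for a generic metric, the union of any two embedded minimal hypersurfaces that are distinct, connected and homologous mod $2$ is a limit interface (Corollary \ref{generic}).

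\begin{remark}
If $n\ge2$ and $S\neq\emptyset$, no family of solutions that is continuous on a whole interval $(0,\e_0)$ satisfies both (i) and (ii); see Proposition \ref{gaps}. We do not decide whether (i) alone can be achieved for $\e\in\mathcal B$. We do not treat triple points or tangencies.
\end{remark}

The closest earlier work is on surfaces, where min-max solutions converge to immersed geodesics \cite{ManS,CM}. Caju, Gaspar and Marx-Kuo \cite{CGM} use this to obtain immersed minimal hypersurfaces of cohomogeneity two. Liu, Pacard and Wei \cite{LPW} announced a construction of solutions near intersecting geodesics, with the index formula stated above for $n=1$. The main content of Theorem \ref{main} is thus the higher-dimensional case, where the crossings cause resonance. A different resonance, due to parallel layers, occurs in \cite{PKWY}.

The proof goes as follows. We first construct approximate solutions with error $O(\e^\infty)$, by matching layers along $\Gamma$ with four-end solutions along $S$. The linearized operator then has two kinds of small eigenvalues. Some come from $-\e^2J$. The others come from $-\e^2\Delta_S-\lambda$ and pass through zero as $\e$ varies. We show that the two kinds decouple and that the second kind crosses zero with positive speed, which gives invertibility for most $\e$. This way of avoiding resonance is due to Malchiodi and Montenegro \cite{MM}; see also \cite{MMP}. The Killing fields are handled by the test function argument of \cite{CG}, which follows \cite{PKW}.

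Section \ref{pre} treats the planar models. Section \ref{approx} constructs the approximate solutions, and Section \ref{linear} studies their linearization. Theorem \ref{main} is proved in Section \ref{proof}, and Section \ref{applications} contains its consequences.

\section{Preliminaries}\label{pre}

\subsection{Four-end solutions}
The heteroclinic solution is $\HH=\tanh$, and $\int\HH'^2=\sigma$. The operator $L_1=-\partial_\tau^2+W''(\HH)$ annihilates $\HH'$ and is coercive on its orthogonal complement. We write $\la x\ra=(1+|x|^2)^{1/2}$. A function on $\R$ or $\R^2$ is \emph{decaying} if it is $O(e^{-\delta|x|})$ for some $\delta>0$, together with all its derivatives, including those in any parameters.

Given $\alpha\in(0,\pi)$ and $b\in\R$, put $p=\sin\frac\alpha2$ and $q=\cos\frac\alpha2$. For each quadrant $e$ of $\R^2$, let $\tau_e,\rho_e$ be the affine functions given on $e$ by
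\[
\tau_e=p|x_1|-q|x_2|-b,\qquad \rho_e=q|x_1|+p|x_2| .
\]
The half-line $\{\tau_e=0,\ \rho_e>0\}$ is the \emph{end} $e$. We fix cutoffs $\chi_e$ which vanish near the origin, are supported in slight enlargements of the quadrants, and are permuted by the reflections in the axes. Outside a ball they are homogeneous of degree zero, their sum is $1$, and $\chi_e=1$ on a cone around the end $e$.

An \emph{even four-end solution} is a solution of $\Delta U=W'(U)$, even in $x_1$ and $x_2$, such that $U-\sum\chi_e\HH(\tau_e)$ is decaying for some $\alpha,b$. Let $L_U=-\Delta+W''(U)$. We call the solutions of $L_U\phi=0$ Jacobi fields of $U$. Let $\mathcal D$ be the space of functions $\sum_e\chi_e(\beta_e+\beta_e'\rho_e)\HH'(\tau_e)$. We use the following known facts.
\begin{enumerate}
\item[(a)] $x_1\partial_{x_1}U>0$ for $x_1\ne0$ and $x_2\partial_{x_2}U<0$ for $x_2\neq0$ \cite{Gui}. Also $P:=W(U)-\frac12|\nabla U|^2>0$ \cite{Mod,CGS}.
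\item[(b)] $U$ has no nonzero decaying Jacobi field. The even four-end solutions form a smooth one-dimensional manifold $\mathcal M$, and $\alpha:\mathcal M\to(0,\pi)$ is proper \cite{PKP,KLP}.
\item[(c)] For small $\delta>0$, the map $L_U:e^{-\delta\la x\ra}H^2\oplus\mathcal D\to e^{-\delta\la x\ra}L^2$ is onto. Every Jacobi field of polynomial growth is an element of $\mathcal D$ plus a decaying function.
\item[(d)] The saddle solution, which lies in $\mathcal M$, has Morse index one \cite{Sch}; see also \cite{GLW}.
\end{enumerate}
Fact (c) is the Fredholm theory and linear decomposition lemma of \cite{PKP}, combined with (b). Indeed, by Green's formula an element of the cokernel is a Jacobi field with no component in $\mathcal D$.

The angle varies along $S$, so we need it to be a coordinate on $\mathcal M$. Facts (a)--(d) do not say this, and we prove it in Section \ref{bounded}.

\begin{proposition}\label{planar}
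There is a smooth family $U_\alpha$, $\alpha\in(0,\pi)$, of even four-end solutions with angle $\alpha$. The operator $L_\alpha=L_{U_\alpha}$ has exactly one negative eigenvalue $-\lambda(\alpha)$, and its bounded kernel is spanned by the partial derivatives of $U_\alpha$.
\end{proposition}

The essential spectrum of $L_U$ is $[0,\infty)$. Thus $-\lambda$ is isolated, and its normalized positive eigenfunction $Z_\alpha$ is even, decaying and smooth in $\alpha$.

We mostly use the coordinates $t_1=px_1-qx_2$ and $t_2=px_1+qx_2$. They satisfy $|\nabla t_i|=1$ and $\nabla t_1\cdot\nabla t_2=-\cos\alpha$, and each $\tau_e$ has the form $\pm t_i-b$. The reflections generate the same group as $t\mapsto-t$ and $t_1\leftrightarrow t_2$. In these coordinates the quadrants and the directions of the ends do not depend on $\alpha$. Hence the maps in (c) are smooth in $\alpha$. On any compact range of angles they have right inverses that are smooth in $\alpha$ and, after averaging, commute with the reflections.

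\subsection{The quadratic form}
Let $L=-\Delta+V$ be a Schr\"odinger operator on a Riemannian manifold, with quadratic form $Q$. Given functions $w_1,w_2$, write $f\cdot w=f_1w_1+f_2w_2$ and $\Omega=w_1\nabla w_2-w_2\nabla w_1$. Integration by parts gives
\begin{multline}\label{identity}
Q(f\cdot w+\psi)=Q(\psi)+\int\Big|\sum_i w_i\nabla f_i\Big|^2+2\sum_i\int\nabla f_i\cdot(w_i\nabla\psi-\psi\nabla w_i)\\
+\int\Omega\cdot(f_2\nabla f_1-f_1\nabla f_2)+\int(f\cdot Lw)(f\cdot w+2\psi).
\end{multline}

Take $L=L_U$ with $U\in\mathcal M$, and $w_i=\partial U/\partial t_i$. Then $Lw_i=0$, the function $w_i$ decays exponentially in $t_i$, and $\Omega$ is decaying. Consider the Hilbert space of triples $(f_1(t_2),f_2(t_1),\psi(t))$ with squared norm $|f(0)|^2+\|f'\|_{L^2}^2+\|\psi\|^2_{H^1}$. Let $\mathcal X$ be the space of functions $f\cdot w+\psi$, with the quotient norm. Test functions are dense in $\mathcal X$, and by \eqref{identity} $Q$ extends continuously to $\mathcal X$. Put
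\[
F\phi=\sigma^{-1}\Big(\int\phi w_1\,dt_1,\ \int\phi w_2\,dt_2\Big).
\]
If $\phi=f\cdot w+\psi$, then $\|F\phi-f\|_{H^1}$ is bounded by a multiple of the norm of the triple. So $\phi\mapsto(F\phi,\phi-F\phi\cdot w)$ identifies $\mathcal X$ with the range of a bounded projection on the space of triples. This projection and the form \eqref{identity} depend continuously on $U$.

\begin{lemma}\label{fred}
On $\mathcal X$, the form $Q$ is the sum of a coercive and a compact form. Its kernel is the space of bounded Jacobi fields.
\end{lemma}

\begin{proof}
Choose smooth $\eta_e$ with $\sum\eta_e^2=1$ on $\R^2$, which outside a ball are homogeneous of degree zero and supported like $\chi_e$. Let $Q_e$ be the form of $-\Delta+W''(\HH(\tau_e))$. For a test function $\phi$,
\[
\sum_eQ_e(\eta_e\phi)\le Q(\phi)+\int\Big(C\la t\ra^{-4}+\sum_e|\nabla\eta_e|^2\Big)\phi^2 .
\]
The last integral is compact on $\mathcal X$, because $f=O(\la t\ra^{1/2})$ and $\nabla\eta_e$ tends to zero and vanishes in cones around the ends. Write $\eta_e\phi=f_e(\rho_e)\HH'(\tau_e)+\psi_e$, with $\psi_e\perp\HH'$ for each $\rho_e$. Then $Q_e(\eta_e\phi)$ controls $\|f_e'\|^2+\|\psi_e\|_{H^1}^2$. Replacing the argument $\rho_e$ of $f_e$ by $\rho_e+c(\tau_e+b)$, which for a suitable $c$ is a multiple of one of the $t_i$, changes $f_e\HH'$ by at most $C\|f_e'\|$ in $H^1$. Since $\phi=\sum\eta_e(\eta_e\phi)$, we get
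\[
\|\phi\|_{\mathcal X}^2\le C\sum_e Q_e(\eta_e\phi)+C\int\la t\ra^{-4}\phi^2 .
\]
This proves the first claim. The second follows from (c).
\end{proof}

\subsection{Bounded Jacobi fields}\label{bounded}
The next proof uses two classical devices: a potential $\xi$ for the stress-energy tensor, and the Lelieuvre-Moutard conjugate $X$ of a Jacobi field. In it, subscripts on $U$ and $\phi$ denote derivatives in $x_1,x_2$.

\begin{lemma}\label{nobounded}
If $U\in\mathcal M$ has index at most one, its bounded Jacobi fields are spanned by $U_1,U_2$.
\end{lemma}

\begin{proof}
We may assume that the bounded Jacobi field $\phi$ has a parity in each variable. By (c), $\phi-\beta\HH'(\tau_e)$ decays in the first quadrant for some $\beta$. If $\phi$ is odd in exactly one variable, (b) shows that it is a multiple of $U_1$ or $U_2$. If it is odd in both, Green's formula with $x_1U_2-x_2U_1$ gives $\beta=0$, so $\phi=0$. Suppose then that $\phi\ne0$ is even in both variables.

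Let $G=1-U^2$, $\gamma=1/G$, $d=\operatorname{artanh}U$ and $v=\phi/G$. Primes denote derivatives in $U$. We have $\nabla P=\cof(D^2U)\nabla U$ and $\Delta d=-2\gamma'P$. The equations for $U$ and $\phi$ are the compatibility conditions for vector fields $\xi,X$ with
\[
\partial_j\xi_i=P\delta_{ij}+U_iU_j,\qquad
\partial_jX_i=\phi\cof(D^2U)_{ij}-(\nabla U\cdot\nabla\phi)\delta_{ij}+\phi_iU_j .
\]
If $\phi$ is replaced by $U_k$, the second system is solved by $Pe_k$. It follows that $\nabla X$ is decaying. We normalize $\xi(0)=0$ and $X\to0$ at infinity.

\smallskip\emph{Step 1: asymptotics.} Let $E$ denote decaying terms. We claim that in the sector $\{t_1,t_2\ge0\}$
\begin{equation}\label{far}
\partial_{x_1}d=p+E,\quad v=\beta+E,\quad X=\tfrac\beta pPe_1+G^2E,\quad \xi=\sigma pe_1+O(G^2).
\end{equation}
Put $a_i=1-\HH(t_i-b)$. The functions $1-U-a_1-a_2$ and $\phi-\beta U_1/p$ decay along both ends that bound the sector. They solve equations $(\Delta-c)w=O(a_1a_2)$, where $c\to4$ as $\min t_i\to\infty$. For small $\kappa>0$ we have $|(2-\kappa)\nabla t_i+\kappa e_1|<2$, so $\sum_ie^{-(2-\kappa)t_i-\kappa x_1}$ is a barrier where $\min t_i$ is large. Since $\min t_i\le px_1$, both functions are $O(e^{-2\min t_i-\kappa(1-p)x_1})$.

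With elliptic estimates, this gives $G\asymp e^{-2\min t_i}$ and the first two formulas. The other two follow by integrating along horizontal rays. The limit of $\xi$ is determined by symmetry and by its jump $\sigma\nabla\tau_e$ across each end. Analogous formulas hold in the other three sectors.

\smallskip\emph{Step 2: signs.} Let
\[
h=X\cdot\nabla U-\phi P,\qquad K=\phi\det D^2U-\nabla P\cdot\nabla\phi .
\]
Thus $K$ is the determinant of the $1$-jets of $\phi,U_1,U_2$. If $K$ vanished at a point, some nonzero bounded Jacobi field $w$ would vanish there with its gradient. By the Jordan curve theorem, $w$ would have at least three nodal domains. Its restrictions to these domains lie in $\mathcal X$, and a cutoff argument shows that $Q$ vanishes on their span. A nontrivial combination of two of them is orthogonal to the negative eigenspace, so it lies in the kernel of $Q$. It also vanishes on an open set, which contradicts unique continuation. Changing the sign of $\phi$ if needed, we have $K>0$.

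Differentiation gives $\nabla h=D^2U\,X-P\nabla\phi$, and then
\begin{equation}\label{hK}
\Delta h=W''h+2K,\qquad \nabla P\cdot\nabla\frac h{|\nabla U|}=\frac{PK}{|\nabla U|}>0\quad(x\ne0).
\end{equation}
By (a), the origin is the only critical point of $U$, and $\det D^2U(0)\le0$. Hence $\phi(0)<0$ and $h(0)>0$. By \eqref{far}, $h/|\nabla U|\to0$ at infinity. By \eqref{hK}, it has no critical point. Therefore $h\ge0$.

\smallskip\emph{Step 3: two integral identities.} We have $\Div X=\phi W'-\nabla U\cdot\nabla\phi$. So for any function $k(U)$,
\begin{equation}\label{divk}
\Div\big(k'X+\tfrac12\nabla(k\phi)\big)=k''h+\phi\big(k''W+\tfrac32k'W'+\tfrac12kW''\big).
\end{equation}
For $k=W$ the last bracket is $\frac32(WW')'$. The function $\ell=G(5-U^2)$ satisfies $L_U\ell=-24GP-2(WW')'$. With \eqref{hK} we obtain
\[
\Div\big(W'X+\tfrac12\nabla(W\phi)+\tfrac34(\ell\nabla\phi-\phi\nabla\ell)-\nabla h\big)=-18GP\phi-2K .
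\]
This vector field decays, because its two middle terms cancel when $U=\HH$ and $\phi=\HH'$. Thus
\begin{equation}\label{neg}
\int GP\phi=-\tfrac19\int K<0 .
\end{equation}

For $k=\gamma$ the last bracket in \eqref{divk} vanishes. Write $A=\xi\cdot\nabla U$, $D=P+|\nabla U|^2$ and $Y=X\cdot\nabla U$. Then
\begin{align*}
\Div\big(|\xi|^2(\gamma'X+\tfrac12\nabla v)\big)&=\gamma''|\xi|^2h+2\gamma'(P\,\xi\cdot X+AY)+(P\xi+A\nabla U)\cdot\nabla v,\\
\Div\big((\xi\cdot X)\nabla d\big)&=-2\gamma'P\,\xi\cdot X+\gamma DY+v\,\xi\cdot\nabla P+(|\nabla U|^2\xi-A\nabla U)\cdot\nabla v,\\
\Div\big(\gamma(AX-Y\xi)\big)&=-2\gamma'AP\phi-\gamma PY-v\,\xi\cdot\nabla P-A\nabla U\cdot\nabla v,\\
\Div\big(v(A\nabla U-D\xi)\big)&=-2PDv+(A\nabla U-D\xi)\cdot\nabla v .
\end{align*}
The right-hand sides add up to
\begin{equation}\label{pos}
h\big(\gamma''|\xi|^2+2\gamma'\xi\cdot\nabla U+\gamma|\nabla U|^2\big)-GP\phi .
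\end{equation}
The bracket is nonnegative, since $\gamma\gamma''-\gamma'^2=2(1+U^2)G^{-4}$.

We compute the flux of the four fields out of $[-qR,qR]\times[-pR,pR]$ as $R\to\infty$. The second and third fields decay. By \eqref{far}, the normal component of the first field on the right side of the rectangle is $-\frac12\beta\sigma^2p\,\partial_{x_2}^2d+E$. Its integral tends to $\beta\sigma^2pq$, and the same holds on each of the other sides. Along the end $e$, the fourth field equals $-\beta\HH'(\tau_e)^2(\xi\cdot\nabla\rho_e)\nabla\rho_e+E$, and $\xi\cdot\nabla\rho_e\to\sigma pq$. So each end contributes $-\beta\sigma^2pq$. The total flux tends to zero, and \eqref{pos} gives $\int GP\phi\ge0$. This contradicts \eqref{neg}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
The elements of $\mathcal M$ of index at most one form a closed set. At each of them the kernel of $Q$ has dimension two, the least possible. By Lemma \ref{fred}, the index is constant nearby. By (d), the index is therefore one on the whole component of the saddle solution. A nonzero tangent vector to this component with $d\alpha=0$ would be a bounded even Jacobi field, which Lemma \ref{nobounded} excludes. So on this component $\alpha$ is a proper local diffeomorphism to $(0,\pi)$, and hence a diffeomorphism.
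\end{proof}

\begin{lemma}\label{coercive}
Let $U=U_\alpha$. There is a linear decomposition $\phi=f\cdot w+\psi$, bounded in $L^2$ and smooth in $\alpha$, such that
\[
\|f'\|^2_{L^2}+\|\psi\|_{H^1}^2\le C\big(Q(\phi)+2\lambda\la\phi,Z_\alpha\ra^2\big)\qquad\text{for all }\phi\in H^1(\R^2).
\]
The constant is locally uniform in $\alpha$.
\end{lemma}

\begin{proof}
The form on the right is nonnegative on $\mathcal X$, and its kernel is spanned by $w_1,w_2$. Choose $c\in\R^2$ so that $\phi-c\cdot w$ is orthogonal to $w_1,w_2$ in $L^2(\{|t|<1\})$. By Lemma \ref{fred}, the form controls $\|\phi-c\cdot w\|_{\mathcal X}^2$. Take $f=c+F(\phi-c\cdot w)$. This map is bounded in $L^2$ because $c-F(c\cdot w)$ is decaying.
\end{proof}

\section{Approximate solutions}\label{approx}

\subsection{Coordinates}
Near $S$ we use coordinates $(s,z_1,z_2)$. Here $s$ is the nearest point of $S$, and $z_1,z_2$ are the signed distances to the two sheets, with $M_+=\{z_1z_2>0\}$. We put $t_i=z_i/\e$. The labelling of the $z_i$ is unique up to the reflections of Section \ref{pre}. All our constructions commute with these reflections, so they are globally defined. In particular $U_{\alpha(s)}(t)$ is well defined.

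Cutting $\Sigma$ along $\iota^{-1}(S)$ gives a compact manifold $\Sigma'$. Its boundary has four points over each $s\in S$, one for each end $e$. Let $\partial_r$ be the inward conormal of $\Sigma'$ and let $\nu$ be the unit normal pointing to $M_+$. In Fermi coordinates $(y,z)\mapsto\exp_y(z\nu)$ over $\Sigma'$ we have $\Delta=\partial_z^2-H_z\partial_z+\Delta_z$, where $H_z$ and $\Delta_z$ are the mean curvature and the Laplacian of the parallel hypersurfaces.

We fix a linear operator extending each normal field $\xi$ along $\iota$ to a vector field $\bar\xi$ on $M$ with normal part $\xi$. Near $S$ one can take $\xi_1(s,z_2)\partial_{z_1}+\xi_2(s,z_1)\partial_{z_2}$. For a small normal field $\zeta$, let $\iota_\zeta$ be the composition of $\iota$ with the time-one flow of $\bar\zeta$. All the objects above are defined for $\iota_\zeta$ and depend smoothly on $\zeta$. We identify the normal bundles of $\iota$ and $\iota_\zeta$. The derivative at $\zeta=0$ of the mean curvature vector of $\iota_\zeta$ is $J$.

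\subsection{Matched expansions}
We first solve, near an arbitrary $\iota_\zeta$, the equation with drift
\begin{equation}\label{drift}
\e^2(\Delta u+\bar\Theta u)-W'(u)=O(\e^\infty),
\end{equation}
where the normal field $\Theta$ is one of the unknowns. We look for $u$ of the form
\begin{equation}\label{ansatz}
u=\sum_e\chi_e(t)\,v\Big(y,\frac z\e-h(y)\Big)+B(s,t)\qquad\text{near }S,
\end{equation}
where each summand uses the Fermi coordinates of its own half-sheet. Near the rest of the hypersurface $u=v(y,z/\e-h(y))$, and elsewhere $u=\pm1$. The data $h,v,B,\Theta$ are smooth in $\e\ge0$. The function $v-\HH$ is Schwartz in its second argument $\tau$, and $B$ is Schwartz in $t$. The three formulas agree up to $O(\e^\infty)$ where they overlap, and we join them with a fixed partition of unity.

\begin{proposition}\label{formal}
For every small $\zeta$ there are formal series
\[
h=\sum_{k\ge0}\e^kh_k,\quad v=\HH+\sum_{k\ge2}\e^kv_k,\quad B=\sum_{k\ge0}\e^kB_k,\quad\Theta=\sum_{k\ge0}\e^k\Theta_k
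\]
such that any data with these Taylor series satisfy \eqref{drift} in every $C^m$ norm. Here $\Theta_0$ is the mean curvature vector of $\iota_\zeta$, $h_0=b(\alpha)$ on $\partial\Sigma'$, and $B_0=U_\alpha-\sum\chi_e\HH(\tau_e)$. The coefficients are functions of $\zeta$. If $\zeta$ depends smoothly on finitely many parameters, then so do they, and \eqref{drift} may be differentiated in the parameters.
\end{proposition}

Data with given Taylor series exist by Borel's lemma, also with parameters.

\begin{proof}
\emph{The outer equations.} Insert $v(y,\tau)$, with $z=\e(\tau+h)$, into the left side of \eqref{drift} and expand in $\e$. The terms of order $0$ and $1$ vanish by the choice of $\HH$ and $\Theta_0$. The function $h$ always appears with a factor $\e^2$. For $k\ge1$, the term of order $k+1$ vanishes if
\begin{equation}\label{outer}
L_1v_{k+1}=\big(\la\Theta_k,\nu\ra-\tilde Jh_{k-1}\big)\HH'+R_k .
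\end{equation}
Here $\tilde J=\Delta_\Sigma+\bar\Theta_0^\top+\partial_z(H_z-\la\bar\Theta_0,\partial_z\ra)|_{z=0}$. It defines a smooth operator on normal fields over $\Sigma$, equal to $J$ when $\zeta=0$. The function $R_k$ is decaying in $\tau$ and is determined by $h_j,\Theta_j,v_{j+1}$ with $j<k$. It contains $h_{k-1}$ only through the term $|\nabla h|^2\HH''$, which is orthogonal to $\HH'$. So $\hat R_k=\sigma^{-1}\int R_k\HH'd\tau$ does not involve $h_{k-1}$.

We claim that \eqref{outer} can be solved with $\Theta_k$ smooth on $\Sigma$, and with $h_{k-1}$ and $\partial_rh_{k-1}$ arbitrarily prescribed on $\partial\Sigma'$. Let $h^*$ be a linear extension of these Cauchy data, and let $\Pi$ be the orthogonal projection onto $\ker J$. For small $\zeta$ the operator $\tilde J-\Pi$ is invertible. Solve
\[
(\tilde J-\Pi)\xi=(\hat R_k-\tilde Jh^*)\nu\quad\text{on }\Sigma .
\]
The solution is $C^1$. It is smooth on $\Sigma'$ up to the boundary, as one sees by differentiating along the cut and using the equation. Let $\xi^*$ be a linear extension of its Cauchy data along the cut, smooth on $\Sigma$. Put $h_{k-1}=h^*+\la\xi-\xi^*,\nu\ra$ and $\Theta_k=\Pi\xi-\tilde J\xi^*$. The right side of \eqref{outer} is now orthogonal to $\HH'$, and we solve for a decaying $v_{k+1}\perp\HH'$. This proves the claim.

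\emph{The inner equations.} A series $\sum\e^kU_k(s,t)$ with $U_0=U_{\alpha(s)}(t)$ formally solves \eqref{drift} if
\begin{equation}\label{inner}
L_{\alpha(s)}U_k=F_k(U_0,\dots,U_{k-1}),\qquad k\ge1 .
\end{equation}
The differential expression $F_k$ has coefficients polynomial in $t$, and involves only $\Theta_0,\dots,\Theta_{k-1}$.

On the half-sheet $e$ we have $y=y(s,\e t)$ and $z=\pm\e t_i$. The distance from $y$ to $\partial\Sigma'$ is $\e\rho_e+O(\e^2|t|^2)$. Re-expanding the outer series at fixed $(s,t)$ gives $\sum\e^kO^e_k$, where $O_0^e=\HH(\tau_e)$ and
\[
O_k^e=-\big(h_k+\rho_e\,\partial_rh_{k-1}\big)\big|_{\partial\Sigma'}\HH'(\tau_e)+\hat O^e_k .
\]
The term $\hat O_k^e$ is a polynomial in $\rho_e$ with coefficients decaying in $\tau_e$. It is determined by $h_0,\dots,h_{k-2}$, by $h_{k-1}|_{\partial\Sigma'}$ and by $v_2,\dots,v_k$. We require that $B_k=U_k-\sum\chi_eO_k^e$ be decaying.

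\emph{The induction.} Let $k\ge1$. Suppose that we know $U_j,\Theta_j,v_{j+1}$ for $j<k$, the functions $h_0,\dots,h_{k-2}$, and $h_{k-1}|_{\partial\Sigma'}$. The outer equations then hold through order $\e^k$, however the remaining data are chosen. Hence $\hat O_k^e$ solves \eqref{inner} with each $U_j$, $j<k$, replaced by $O_j^e$. It follows that $F_k-L_\alpha\sum\chi_e\hat O_k^e$ is decaying. The right inverse in (c) gives a solution
\[
U_k=\sum_e\chi_e\big(\hat O^e_k+(\beta_e+\beta_e'\rho_e)\HH'(\tau_e)\big)+B_k
\]
of \eqref{inner}, with $B_k$ decaying. We set $h_k=-\beta_e$ and $\partial_rh_{k-1}=-\beta_e'$ on $\partial\Sigma'$. Then \eqref{outer} yields $h_{k-1},\Theta_k,v_{k+1}$, which completes the step. Each operation is smooth in parameters.

\emph{The error.} Where $|t|\ge\e^{-1/2}$, and away from $S$, the function $u$ agrees up to $O(\e^\infty)$ with an outer solution or with $\pm1$. Near $S$, regard the left side of \eqref{drift} as a function of $(\e,s,t)$. Its $k$-th derivative in $\e$ is $O(\la t\ra^k)$, and its Taylor series at $\e=0$ vanishes. So it is $O((\e\la t\ra)^k)$ for every $k$, which suffices where $|t|\le\e^{-1/2}$. Derivatives are treated in the same way.
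\end{proof}

\subsection{Removing the drift}
If $X$ is a Killing field, then for every smooth $u$
\begin{equation}\label{killing}
\int_M(\e^2\Delta u-W'(u))\,Xu=0,
\end{equation}
because the flow of $X$ preserves $E_\e$. Also, if $u$ has the form \eqref{ansatz} and $\zeta\to0$ with $\e$, then for all vector fields $X,Y$
\begin{equation}\label{gram}
\frac\e\sigma\int_M(Xu)(Yu)\longrightarrow\int_\Sigma\la X^\perp,Y^\perp\ra .
\end{equation}

Let $\zeta(\e)=\sum_{k\ge1}\e^k\zeta_k$. The coefficient of $\e^k$ in $\sum_j\e^j\Theta_j[\zeta(\e)]$ is $J\zeta_k$ plus a term determined by $\zeta_1,\dots,\zeta_{k-1}$. We choose the $\zeta_k$ successively so that all these coefficients lie in $\ker J$, and we take a smooth $\zeta(\e)$ with this Taylor series. Apply Proposition \ref{formal} to the family $\zeta(\e')$ and then set $\e'=\e$. Call the resulting function $\tilde u_\e$.

All Taylor coefficients of its drift vanish. Otherwise $\Theta=\e^k\xi+O(\e^{k+1})$ with $0\ne\xi\in\ker J$. By hypothesis $\xi=X^\perp$ for a Killing field $X$. Then \eqref{drift}, \eqref{killing} and \eqref{gram} give $\int|\xi|^2=0$, a contradiction. Therefore
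\begin{equation}\label{error}
\e^2\Delta\tilde u_\e-W'(\tilde u_\e)=O(\e^\infty).
\end{equation}

From now on the coordinates are those of $\iota_{\zeta(\e)}$. Its mean curvature is $O(\e)$. Its angle function and its metric on $S$ differ by $O(\e)$ from those of $\iota$. We put
\[
L=-\e^2\Delta+W''(\tilde u_\e),\qquad T\xi=(\e/\sigma)^{1/2}\,\bar\xi\tilde u_\e .
\]
By \eqref{gram}, $T$ preserves $L^2$ inner products in the limit. We write $H^k_\e$ for the Sobolev norms in which each derivative carries a factor $\e$.

A \emph{layer term} is a function which, with all its derivatives $(\e\nabla)^j$, is $O(\la\dist(\cdot,\Gamma)/\e\ra^{-k})$ for every $k$. Its $H^j_\e$ norms are $O(\e^{1/2})$. Differentiating \eqref{ansatz} at a fixed point of $M$ shows that $\e\partial_\e\tilde u_\e$ is a layer term, and that
\begin{equation}\label{deps}
\e\partial_\e\tilde u_\e\to-(t-c(s))\cdot\partial_tU_{\alpha(s)}(t)\quad\text{locally uniformly in }(s,t).
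\end{equation}
Here $c(s)\in\R^2$ is determined by $\zeta_1$.

\begin{lemma}\label{quasi}
For each smooth normal field $\xi$ there are functions $\tilde T\xi$ with
\[
\|\tilde T\xi-T\xi\|_{H^1_\e}=O(\e),\qquad\|L\tilde T\xi+\e^2TJ\xi\|_{L^2}=O(\e^3).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{formal} to $\zeta(\e')+\kappa\xi$, set $\e'=\e$, and differentiate at $\kappa=0$. This gives $L\partial_\kappa u=\e^2(\partial_\kappa\bar\Theta)\tilde u_\e+O(\e^\infty)$, where $\partial_\kappa\bar\Theta=\overline{J\xi}+O(\e)$. The signed distance $z$ to a sheet satisfies $\partial_\kappa z=-\bar\xi z+O(|z|+\e)$. Hence $\partial_\kappa u+\bar\xi\tilde u_\e$ is a layer term. Take $\tilde T\xi=-(\e/\sigma)^{1/2}\partial_\kappa u$.
\end{proof}

\section{The linearized operator}\label{linear}

Let $Q$ be the quadratic form of $L$. Norms without subscript are $L^2$ norms.

\subsection{Splitting off the unstable mode}
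For a function $a$ on $S$, let
\[
\cZ a=\e^{-1}c_\e(s)\,a(s)\,Z_{\alpha(s)}(t),
\]
cut off at a fixed distance from $S$. The factor $c_\e=1+O(\e)$ is chosen so that $\cZ:L^2(S)\to L^2(M)$ is an isometry. Expanding the metric and $\tilde u_\e$ at $S$ gives
\begin{equation}\label{block}
L\cZ a=\cZ\mathcal Aa+\e Ra,\qquad\mathcal A=-\e^2\Delta_S-\lambda,\qquad Ra=\e^{-1}\sum_{j=0}^2r_j(s,t)\cdot(\e\nabla_S)^ja .
\end{equation}
The $r_j$ and their $s$-derivatives are Schwartz in $t$, uniformly in $\e$. Let $\mathcal V_\e=H^1(M)\cap\ker\cZ^*$. Let $\omega=\la t\ra^{-2}$ on the coordinate neighborhood of $S$, and $\omega=0$ elsewhere.

We say that functions $\psi_\e$ \emph{converge} to an $L^2$ normal field $\xi$ if $\|\psi_\e\|\to\|\xi\|$ and $\la\psi_\e,T\xi'\ra\to\la\xi,\xi'\ra$ for all smooth $\xi'$. In that case $\|\psi_\e-T\xi'\|\to\|\xi-\xi'\|$. So this notion is compatible with sums, inner products and multiplication by smooth functions.

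\begin{lemma}\label{garding}
There is $C_0$ such that, for small $\e$, the quantity $\|\psi\|_*^2=\e^{-2}Q(\psi)+C_0\|\psi\|^2$ satisfies
\begin{equation}\label{star}
\|\psi\|^2+\e^{-1}\|\omega\psi\|^2+\|\omega\nabla_s\psi\|^2\le C\|\psi\|_*^2\qquad\text{on }\mathcal V_\e .
\end{equation}
Every sequence $\psi_\e\in\mathcal V_\e$ with $\e\to0$ and $\|\psi_\e\|_*$ bounded has a convergent subsequence.
\end{lemma}

\begin{proof}
Take a partition $\sum\eta_j^2=1$ subordinate to balls of radius at most $\delta$, where $\delta$ is small and independent of $\e$. Then
\[
\sum_jQ(\eta_j\psi)\le Q(\psi)+C\e^2\|\psi\|^2,\qquad\|\cZ^*(\eta_j\psi)\|\le C\e\|\psi\| .
\]
So we may study each $\phi=\eta_j\psi$ separately. Suppose first that the ball is centered on $S$. We work in the metric $\e^{-2}g$, which multiplies all integrals on $M$ by the same factor.

We straighten the layers with the coordinates
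\[
\bar t_i=t_i-\sum_e\pm\chi_e(t)\big(h(y)-b(\alpha(s))\big).
\]
The sum runs over the two ends of the $i$-th sheet, and the sign is the one in $z=\pm z_i$. Since $h-b=O(\e\la t\ra)$, the derivatives of $\bar t-t$ are $O(\e)$. Where $\chi_e=1$ we have $\pm\bar t_i-b=z/\e-h=\tau$. By \eqref{ansatz},
\[
\tilde u_\e=U_{\alpha(s)}(\bar t)+O(\e\omega^2+\e^2).
\]
Let $g_0$ be the sum of $\e^{-2}g|_S$ and the planar metric of angle $\alpha(s)$ in the variables $\bar t$. Then $\e^{-2}g-g_0$ and its first derivatives are $O(\e\la t\ra)$. Let $Q_0$ be the form of $L_0=-\Delta_{g_0}+W''(U_\alpha(\bar t))$, and let $w_i=(\partial_{t_i}U_\alpha)(\bar t)$. We claim that
\begin{equation}\label{Lw}
|Lw_i|+|L_0w_i|\le C\e\omega^2+C\e^2\la t_i\ra^{-2}.
\end{equation}
In $L_0w_i$ only derivatives in $s$ survive, and they contribute $O(\e^2\la t_i\ra^{-2})$. Next, $w_i$ is the sum of a decaying function and of the terms $\pm\HH'(\tau)$, cut off to cones around the two ends. The operator $L-L_0$ contributes $O(\e\omega^2)$ on the decaying part and through the cutoffs. Finally, in both metrics $|\nabla\tau|^2=1+O(\e^2)$ and $\Delta\tau=O(\e^2\la\tau\ra)$, because $H_z=O(\e+|z|)$. This proves \eqref{Lw}.

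Apply Lemma \ref{coercive} for each $s$ to write $\phi=f\cdot w+\phi^\perp$. Put $\mathcal N^2=\|\nabla f\|^2+\|\phi^\perp\|_{H^1}^2$, where $f_i$ is a function on the $i$-th sheet and derivatives along $S$ are included. The decomposition is bounded in $L^2$, and it commutes with derivatives along $S$ up to $O(\e)$. Hence $\|f\|\le C\|\phi\|$ and
\begin{equation}\label{model}
\mathcal N^2\le C\big(Q_0(\phi)+C\|\cZ^*\phi\|^2+C\e^2\|\phi\|^2\big).
\end{equation}
The one-dimensional inequality $\sup f^2\le\|f\|\|f'\|$ gives
\begin{equation}\label{trace}
\int\omega^2|f|^2\le C\mathcal N\|\phi\| .
\end{equation}
Outside a fixed multiple of the ball, $f_iw_i$ and $\phi^\perp$ are $O(\e^\infty)\|\phi\|_{H^1}$ in $H^1$, so we may cut them off there.

Now compute $Q(\phi)$ and $Q_0(\phi)$ by \eqref{identity}. The first three terms are quadratic in $(\nabla f,\phi^\perp,\nabla\phi^\perp)$, and their two versions differ by at most $C\delta\mathcal N^2$. Since $\Omega$ is decaying, the fourth terms differ by at most $C\e\mathcal N\|\phi\|$. By \eqref{Lw} and \eqref{trace}, each of the last terms is at most $C\e\mathcal N\|\phi\|+C\e^2\|\phi\|^2$. For small $\delta$ these errors can be absorbed, so \eqref{model} holds with $Q$ in place of $Q_0$.

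For a ball centered on $\Gamma$ and disjoint from $S$, the same argument applies with the single function $w=\HH'(\tau)$ and the spectral gap of $L_1$. For a ball away from $\Gamma$ we have $W''(\tilde u_\e)\ge c>0$, and we take $f=0$.

Summing over the balls and choosing $C_0$ large, we get $\mathcal N\le C\e\|\psi\|_*$ and $\|\psi\|\le C\|\psi\|_*$. The second term of \eqref{star} is then bounded by \eqref{trace}. The third is bounded because $\|\e\nabla_s\phi\|\le C(\mathcal N+\e\|\phi\|)$ on the balls centered on $S$, while $\omega=O(\e^2)$ on the others. Finally, suppose that $\|\psi_\e\|_*$ is bounded. In the original metric $\|\phi^\perp\|=O(\e)$, and $\e^{1/2}f_i$ is bounded in $H^1$ of the sheet. Rellich's theorem gives a convergent subsequence.
\end{proof}

\begin{lemma}\label{coupling}
For $\psi\in\mathcal V_\e$ and smooth $a$,
\begin{align}
|Q(\cZ a,\psi)|&\le C\e^{3/2}\|a\|_{H^1_\e}\|\psi\|_*,\label{c1}\\
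|Q(\cZ a,\psi)|&\le C\big(\e^2\|a\|_{H^1_\e}+\e^{3/2}\|\mathcal Aa\|\big)\|\psi\|_* .\label{c2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{block}, $Q(\cZ a,\psi)=\e\la Ra,\psi\ra$. In the terms with $j\ge1$ we integrate by parts once in $s$. By \eqref{star}, they are at most $C\e^2\|a\|_{H^1_\e}\|\psi\|_*$. The term with $j=0$ is at most $C\e\|a\|\|\omega\psi\|$, and \eqref{c1} follows. For \eqref{c2}, substitute $a=-\lambda^{-1}(\mathcal Aa+\e^2\Delta_Sa)$ in the term with $j=0$, and estimate the two resulting terms in the same two ways.
\end{proof}

\begin{lemma}\label{spectrum}
For each $j$, the $j$-th eigenvalue of $\e^{-2}Q$ on $\mathcal V_\e$ converges to the $j$-th eigenvalue of $-J$.
\end{lemma}

\begin{proof}
Since $Z_\alpha\perp\partial_{t_i}U_\alpha$, Lemma \ref{quasi} gives $\|\cZ^*\tilde T\xi\|_{H^1_\e}=O(\e)$. Let $T'\xi=(1-\cZ\cZ^*)\tilde T\xi$. By Lemma \ref{quasi} and \eqref{c1},
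\[
\e^{-2}Q(T'\xi,\psi)=-\la TJ\xi,\psi\ra+O(\e^{1/2})\|\psi\|_*\qquad\text{for }\psi\in\mathcal V_\e .
\]
In particular $\|T'\xi\|_*$ is bounded. Taking for $\xi$ the first $j$ eigenfields of $-J$, the min-max principle gives the upper bound. The first $j$ eigenfunctions on $\mathcal V_\e$ are therefore bounded in $\|\cdot\|_*$. By Lemma \ref{garding}, along a subsequence they converge to orthonormal fields. By the last display, these are eigenfields of $-J$ with the limiting eigenvalues. This gives the lower bound.
\end{proof}

\subsection{Resonance}
Let $d=\Null(\Gamma)$. Choose Killing fields $X_1,\dots,X_d$ whose normal parts form an orthonormal basis of $\ker J$. Put
\[
Y_i=(\e/\sigma)^{1/2}X_i\tilde u_\e,\qquad\tilde L_\e\phi=L\phi+\e^2\sum_i\la\phi,Y_i\ra Y_i .
\]
By \eqref{gram}, $Y_i$ converges to $X_i^\perp$. Moreover $\e\partial_\e Y_i$ is bounded in $L^2$.

\begin{lemma}\label{speed}
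Let $\e$ be small, and suppose that $\tilde L_\e\phi=\mu\phi$ with $\|\phi\|=1$ and $|\mu|\le\e^3$. Then $n\ge2$, $S\ne\emptyset$, and
\[
\la\e(\partial_\e\tilde L_\e)\phi,\phi\ra\ge\min_S\lambda .
\]
\end{lemma}

\begin{proof}
Consider any sequence of such eigenfunctions with $\e\to0$, and write $\phi=\cZ a+\psi$ with $\psi\in\mathcal V_\e$. We have $\|L\phi\|\le C\e^2$. So $\phi$ is bounded in $H^2_\e$ and $a$ is bounded in $H^1_\e$. The adjoint of \eqref{block} gives
\begin{equation}\label{Aa}
\|\mathcal Aa\|=\|\cZ^*L\phi-\e R^*\phi\|\le C\e .
\end{equation}
Testing the equation with $\psi$ and using \eqref{c2}, we get $\|\psi\|_*^2\le C+C\|\psi\|_*$. By Lemma \ref{garding}, a subsequence of $\psi$ converges to some $\xi$.

Now test the equation with $\e^{-2}\tilde T\xi'$. Since $\cZ^*T\xi''\to0$ for every smooth $\xi''$, Lemma \ref{quasi} gives $\la\xi,(\Pi-J)\xi'\ra=0$ for all smooth $\xi'$. The operator $\Pi-J$ is invertible, so $\xi=0$. Thus $\|\psi\|\to0$ and $\|a\|\to1$. This is impossible if $S=\emptyset$. If $n=1$, then $\mathcal A=-\lambda$ and it contradicts \eqref{Aa}.

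Let $V=W''(\tilde u_\e)$. Then
\[
\la\e(\partial_\e\tilde L_\e)\phi,\phi\ra=2Q(\phi)+\int_M(\e\partial_\e V-2V)\phi^2+O(\e^2)=\int_M(\e\partial_\e V-2V)(\cZ a)^2+o(1).
\]
Write $V_\alpha=W''(U_\alpha)$. For every $\kappa>0$ and $c\in\R^2$, the lowest eigenvalue of the planar operator with potential $\kappa^2V_\alpha(c+\kappa(t-c))$ is $-\kappa^2\lambda$. Differentiating at $\kappa=1$ gives
\[
\int\big(2V_\alpha+(t-c)\cdot\partial_tV_\alpha\big)Z_\alpha^2=-2\lambda .
\]
By \eqref{deps}, we conclude that $\la\e(\partial_\e\tilde L_\e)\phi,\phi\ra=2\int_S\lambda a^2+o(1)$.
\end{proof}

By \eqref{error}, there is a positive nondecreasing function $\vartheta(\e)=O(\e^\infty)$ such that
\begin{equation}\label{theta}
\|\e^2\Delta\tilde u_\e-W'(\tilde u_\e)\|_{L^\infty}\le\vartheta(\e)^3 .
\end{equation}
Let $\mathcal B$ be the set of $\e\in(0,\e_0)$ for which $\tilde L_\e$ has an eigenvalue in $[-\vartheta(\e),\vartheta(\e)]$.

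\begin{proposition}\label{measure}
If $\e_0$ is small, then $|\mathcal B\cap(0,r)|=O(r^k)$ for every $k$. Moreover $\mathcal B=\emptyset$ if $n=1$ or $S=\emptyset$.
\end{proposition}

\begin{proof}
The second claim is part of Lemma \ref{speed}. The ordered eigenvalues $\mu_j(\e)$ of $\tilde L_\e$ are locally Lipschitz. Almost everywhere, $\mu_j'=\la(\partial_\e\tilde L_\e)\phi,\phi\ra$ for some unit eigenfunction $\phi$ \cite{Kato}. On $[r/2,r]$, Lemma \ref{speed} gives $\mu_j'\ge c/r$ wherever $|\mu_j|\le(r/2)^3$. So $\mu_j$ crosses $[-\vartheta(r),\vartheta(r)]$ at most once, during an interval of length at most $Cr\vartheta(r)$. Since $\tilde L_\e\ge-\e^2\Delta-C$, Weyl's law shows that at most $Cr^{-n-1}$ eigenvalues do so. Hence $|\mathcal B\cap[r/2,r]|\le Cr^{-n}\vartheta(r)$, and we sum over dyadic intervals.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Existence of solutions}
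Let $\e\notin\mathcal B$ be small and write $\vartheta=\vartheta(\e)$. The inverse of $\tilde L_\e$ has norm at most $\vartheta^{-1}$ on $L^2$. By elliptic estimates on balls of radius $\e$, its norm on $C^0$ is at most $\Lambda=C\e^{-(n+1)/2}\vartheta^{-1}$. Consider the map
\[
\phi\mapsto\tilde L_\e^{-1}\big(\e^2\Delta\tilde u_\e-W'(\tilde u_\e+\phi)+W''(\tilde u_\e)\phi\big).
\]
Since $\Lambda^2\vartheta^3\to0$, estimate \eqref{theta} shows that it is a contraction of the ball of radius $2\Lambda\vartheta^3$ in $C^0(M)$. Its fixed point $\phi$ is $o(\vartheta)$ in $C^0$, and hence $O(\e^\infty)$ in $C^1$. The function $u_\e=\tilde u_\e+\phi$ satisfies
\[
\e^2\Delta u_\e-W'(u_\e)=\sum_ic_iY_i,\qquad c_i=\e^2\la\phi,Y_i\ra .
\]
As in \cite{CG}, we test this equation with $(\e/\sigma)^{1/2}X_ju_\e$. By \eqref{killing} and \eqref{gram}, $\sum_i(\delta_{ij}+o(1))c_i=0$ for every $j$. So all $c_i$ vanish and $u_\e$ solves \eqref{AC}. Property (i) follows from \eqref{ansatz}, and Proposition \ref{measure} gives the claims about $\mathcal B$.

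\subsection{Index and nullity}
Let $L_u$ and $Q_u$ be the linearized operator at $u_\e$ and its form. The potentials of $L_u$ and $L$ differ by $o(\vartheta)$. Hence $L_u+\e^2\sum\la\cdot,Y_i\ra Y_i$ is invertible, and $\dim\ker L_u\le d$. The functions $X_iu_\e$ lie in $\ker L_u$, and they are independent by \eqref{gram}. This proves (ii).

By \eqref{block}, $Q(\cZ a)=\la\mathcal Aa,a\ra+O(\e)\|a\|_{H^1_\e}^2$. Together with \eqref{c1}, this shows that for each $\eta>0$ and small $\e$ we have $Q^-\le Q_u\le Q^+$, where
\[
Q^\pm(\cZ a+\psi)=\Big[\la\mathcal Aa,a\ra\pm C_\eta\e\|a\|_{H^1_\e}^2\Big]+\Big[Q(\psi)\pm\eta\e^2\|\psi\|_*^2\Big],\qquad\psi\in\mathcal V_\e .
\]
Fix $\eta$ small. By Lemma \ref{spectrum}, the second bracket of $Q^+$ has at least $\ind(\Gamma)$ negative eigenvalues, and that of $Q^-$ has at most $\ind(\Gamma)+d$ nonpositive ones. The first bracket of $Q^+$ has at least $N(\e^{-1}-C)$ negative eigenvalues, and that of $Q^-$ has at most $N(\e^{-1}+C)$ nonpositive ones. The $O(\e)$ difference between $\iota_{\zeta(\e)}$ and $\iota$ affects only the constant $C$. Therefore
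\[
m(u_\e)\ge\ind(\Gamma)+N(\e^{-1}-C),\qquad m(u_\e)+n(u_\e)\le\ind(\Gamma)+d+N(\e^{-1}+C).
\]
Since $n(u_\e)=d$, this proves (iii). \qed

\section{Applications and concluding remarks}\label{applications}

\subsection{Generic metrics}
White \cite{W1,W2} proved the following for a generic metric in any conformal class. Every closed immersed minimal hypersurface of multiplicity one is nondegenerate, and the normals to its sheets through any point are linearly independent.

\begin{corollary}\label{generic}
Let $g$ be such a metric. Let $\Gamma$ be either the union of two distinct connected closed embedded minimal hypersurfaces or, if $n=1$, any finite union of distinct primitive closed geodesics. Then $\Gamma$ is a multiplicity one limit interface if and only if it is null-homologous mod $2$.

If moreover $\Ric>0$ and $2\le n\le6$, there are infinitely many limit interfaces whose singular set has dimension $n-1$.
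\end{corollary}

\begin{proof}
In both cases $\Gamma$ is nondegenerate and has transversal double points, so Theorem \ref{main} gives sufficiency. Conversely, by \cite{HT}, the set where a limit interface has odd multiplicity agrees almost everywhere with the reduced boundary of the limit phase. This gives necessity.

If $\Ric>0$ and $2\le n\le6$, then $M$ contains infinitely many connected embedded minimal hypersurfaces \cite{MN}, and any two of them meet \cite{Fr}. Infinitely many of them lie in one class of the finite group $H_n(M;\mathbb Z_2)$.
\end{proof}

Thus the index bound in the regularity theory of \cite{TW,Gua} cannot be dropped, even for generic metrics and multiplicity one.

\subsection{Resonance cannot be avoided}

\begin{proposition}\label{gaps}
Let $n\ge2$ and $S\ne\emptyset$. There is no continuous map $\e\mapsto u_\e$ from an interval $(0,\e_0)$ to $C^0(M)$ whose values solve \eqref{AC}, satisfy (i), and have constant nullity.
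\end{proposition}

\begin{proof}
The eigenvalues of the linearized operators would be continuous in $\e$. Constant nullity would then force constant index. By \cite{TW,Gua}, $\Gamma$ would be embedded outside a set of dimension at most $n-7$, whereas $\dim S=n-1$.
\end{proof}

\subsection{Other potentials and final remarks}
The formula for $W$ was used only to prove Proposition \ref{planar}. Theorem \ref{main} therefore holds for every smooth even double-well potential, in the sense of \cite{CG}, for which that proposition is true on an open interval containing $\alpha(S)$. This is no restriction when $S=\emptyset$. Nor is it a restriction for the sine-Gordon potential $1+\cos\pi u$ used in \cite{CM}. Its four-end solutions are explicit, and Liu and Wei \cite{LW} proved that they have index one and a two-dimensional bounded kernel.

For $n\ge2$, triple points persist under perturbation of the metric, so Corollary \ref{generic} does not cover all immersed minimal hypersurfaces. To treat a triple point by our method, one would first need entire solutions in $\R^3$ asymptotic to three given planes, with control of their oscillation along the six double rays. We leave this open.

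\end{document}
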